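\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,bm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\p}{\partial}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\dist}{\mathop{\rm dist}\nolimits}
\renewcommand{\Re}{\mathop{\rm Re}}
\renewcommand{\Im}{\mathop{\rm Im}}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\begin{document}

\title{Orbital instability of low-frequency solitary waves\\
in the massive Gross--Neveu model}
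\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the cubic Dirac equation with scalar self-interaction on the
line, known as the Soler or massive Gross--Neveu model. Numerical work has
led to the expectation that all its solitary waves are stable. We prove that
every solitary wave of sufficiently small frequency is orbitally unstable.
The instability is algebraic in time and does not come from an unstable
eigenvalue. It is driven by an internal mode of positive energy whose second
harmonic radiates more negative than positive energy.
\end{abstract}

\section{Introduction}

This paper concerns the dynamical stability of solitary waves of the equation
\begin{equation}\label{nld}
\ii\p_t\psi=D_m\psi-(\psi^*\beta\psi)\beta\psi,
\qquad \psi(t,x)\in\C^2,\quad x\in\R,
\end{equation}
where $D_m=-\ii\alpha\p_x+m\beta$ and $m>0$. This is the one-dimensional
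Soler model \cite{Sol70}, or massive Gross--Neveu model \cite{GN74,LG75}.
For each $\omega\in(0,m)$ it has an explicit solitary wave
$\phi_\omega(x)e^{-\ii\omega t}$. The energy has infinite Morse index at
these waves, so the usual variational theory does not decide their stability.

The question has been debated since the 1970s. Energy arguments suggested
instability at low frequencies \cite{Bog79,SV86}, but early simulations did
not support them \cite{AS83}. Computations of the Evans function found no
unstable eigenvalues \cite{BC12a}. Later simulations reported instability
for $\omega\lesssim0.56\,m$ \cite{SQM14}. This was attributed to the
numerical method in \cite{CPS17,Lak18}, and the waves have since been
expected to be stable at all frequencies.

Most rigorous work on the Soler model deals with the linearized equation.
Boussa\"id and Comech \cite{BC16} studied how unstable eigenvalues can emerge
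from the essential spectrum. For other powers, spectral instability and
stability near $\omega=m$ were proved in \cite{CGG14,BC19}. Further spectral
results in one dimension are in \cite{ARSV23,ARS25}. Asymptotic stability was
proved in \cite{BC12b,CPS17} under spectral and symmetry assumptions, in
three dimensions and for quintic or higher nonlinearities in one dimension,
respectively. The proof of orbital stability in the massive Thirring model
\cite{PS14} rests on integrability. None of these nonlinear results applies
to \eqref{nld}.

\begin{definition}
Put $\dist_N(\psi)=\inf_{\theta,y\in\R}
\|\psi-e^{\ii\theta}\phi_\omega(\cdot-y)\|_{H^N}$.
The solitary wave is \emph{orbitally unstable} if for every $N\ge1$ there is
$\epsilon_0>0$ with the following property: there are
$\rho_0\in C_c^\infty$ of arbitrarily small $H^N$ norm such that the solution
with initial value $\phi_\omega+\rho_0$ satisfies
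$\dist_0(\psi(t))\ge\epsilon_0$ at some $t>0$.
\end{definition}

We prove that \emph{all solitary waves of \eqref{nld} with sufficiently small
$\omega>0$ are orbitally unstable}. The mechanism is as follows.

\begin{enumerate}
\item
An internal mode of frequency $\lambda<m-\omega$ radiates at the frequency
$2\lambda$. If $2\lambda$ lies beyond the embedded threshold $m+\omega$, which
requires $\omega<m/3$, the radiation has components of both signs of energy.
When the negative one prevails, a mode of positive energy grows.
\item
As $\omega\to0$, the wave turns into two fronts joined by a long plateau, like
the kink--antikink states of \cite{DHN75}. The plateau is a cavity with many
internal modes. The balance between the two kinds of radiation depends on the
phase which the second harmonic acquires in crossing the cavity.
\item
For a certain phase, interference cancels the positive contribution, much as
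in a Fano antiresonance \cite{Fan61}. A strictly negative contribution
remains. For every small $\omega$, some internal mode has nearly this phase.
\end{enumerate}

Radiation damping of internal modes, the nonlinear Fermi golden rule, goes
back to \cite{Sig93,BP95,SW99}. For Schr\"odinger equations it is known to
cause instability when the mode has negative energy \cite{Cuc09,KPS15}. Here
the mode has positive energy and is algebraically simple in its parity class.
Such eigenvalues were not expected to cause instability; see the remarks in
\cite[Section 2]{CPS17}.

The paper is organized as follows. Section~\ref{s:results} states the
results. In Section~\ref{s:scalar} we reduce the first two orders of
perturbation theory to a scalar equation. Section~\ref{s:limit} treats the
limit $\omega\to0$ and produces the required mode. In
Section~\ref{s:nonlinear} we construct a solution which escapes from the
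solitary wave. The appendix contains a high-frequency resolvent estimate.

\subsection{Notations}

By scaling we take $m=1$. We choose $\alpha=-\sigma_2$, $\beta=\sigma_3$ and
put $J=\ii\sigma_2$, so that $D=D_1=J\p_x+\beta$ has real coefficients. These
matrices act diagonally on pairs $\bm r=(r_+,r_-)\in\C^2\times\C^2$. We set
\[
\Sigma\bm r=(r_+,-r_-),\qquad \bm r^\dagger=(\bar r_-,\bar r_+).
\]
A dot denotes the bilinear product, and $\langle a,b\rangle=\int a^*b\,dx$.
A spinor, or a pair of spinors, is \emph{even} if $\beta\psi(-x)=\psi(x)$.
For fixed $N\ge1$, $X$ is the even part of $H^N(\R,\C^4)$, and
$X_\pm=\langle x\rangle^{\mp2}X$, $X_\infty=W^{N,\infty}(\R,\C^4)$.
The spectral parameter is $z$, and $w=z^2$.

\section{Main results}\label{s:results}

Let $\kappa=\sqrt{1-\omega^2}$. The profile $\phi=\phi_\omega$ and its scalar
density are \cite{LG75,BC12a}
\[
\phi=\frac{\sqrt2\,\kappa}{1+\omega\cosh2\kappa x}
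\begin{bmatrix}\sqrt{1+\omega}\,\cosh\kappa x\\
\sqrt{1-\omega}\,\sinh\kappa x\end{bmatrix},
\qquad
S=\phi\cdot\beta\phi=\frac{2\kappa^2}{1+\omega\cosh2\kappa x}.
\]
The charge $Q=\|\phi\|_{L^2}^2=2\kappa/\omega$ satisfies $Q'(\omega)<0$.

\begin{theorem}[Instability at low frequencies]\label{t:main}
There is $\omega_0>0$ such that the following holds for every
$\omega\in(0,\omega_0)$. For any $N\ge1$ and $\eta>0$ there are $t_0,C>0$ and
an even solution $\psi\in C((-\infty,-t_0],H^N)$ of \eqref{nld} with
\begin{equation}\label{rate}
C^{-1}|t|^{-1/2}\le\dist_0(\psi(t))\le\dist_N(\psi(t))\le C|t|^{-1/2+\eta},
\qquad t\le-t_0 .
\end{equation}
The solitary wave $\phi_\omega e^{-\ii\omega t}$ is orbitally unstable.
\end{theorem}

To describe the mode responsible, write
$\psi=e^{-\ii\int(\omega+\nu)dt}(\phi+r)$ with a real function $\nu(t)$.
For $\bm r=(r,\bar r)$ and $\bm\phi=(\phi,\phi)$, equation \eqref{nld} becomes
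\begin{equation}\label{eq-r}
\ii\Sigma\p_t\bm r
=\cL\bm r-\cN_2(\bm r,\bm r)-\cN_3(\bm r)-\nu(\bm\phi+\bm r).
\end{equation}
Here $\cN_2$ is symmetric and bilinear and, with
$\sigma(\bm r)=\bm\phi\cdot\beta\bm r$,
\begin{gather*}
\cL\bm r=(D-\omega-S\beta)\bm r-\sigma(\bm r)\beta\bm\phi,\\
\cN_2(\bm r,\bm r)=\sigma(\bm r)\beta\bm r+(r_-\cdot\beta r_+)\beta\bm\phi,
\qquad
\cN_3(\bm r)=(r_-\cdot\beta r_+)\beta\bm r .
\end{gather*}
The operator $\cL$ is real and self-adjoint.

Let $z>1+\omega$ and $k_\pm=\sqrt{(z\pm\omega)^2-1}>0$. A solution of
$(\cL-z\Sigma)\bm r=\bm F$, with $\bm F$ exponentially decaying, is
\emph{outgoing} if $r_\pm=c_\pm e^{\ii k_\pm x}+o(1)$ as $x\to+\infty$.
Its flux is
\[
\lim_{x\to+\infty}\bm r^*\alpha\bm r
=\frac{k_+}{z+\omega}|c_+|^2-\frac{k_-}{z-\omega}|c_-|^2 .
\]
We call $z$ \emph{regular} if the homogeneous equation has no nonzero even
outgoing solution. Every even $\bm F$ then has exactly one even outgoing
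solution.

\begin{definition}\label{d:anti}
A number $\lambda\in(\frac{1+\omega}2,1-\omega)$ is an \emph{antidamped mode}
if:
\begin{enumerate}
\item
the even $L^2$ kernel of $\cL-\lambda\Sigma$ is spanned by a real function
$\bm\xi$, and $K=\langle\bm\xi,\Sigma\bm\xi\rangle>0$;
\item
$n\lambda$ is regular for every integer $n\ge2$;
\item
the even outgoing solution $\bm Y$ of
$(\cL-2\lambda\Sigma)\bm Y=\cN_2(\bm\xi,\bm\xi)$ has flux $\Phi<0$.
\end{enumerate}
\end{definition}

Theorem~\ref{t:main} follows from the next two theorems, proved in
Sections~\ref{s:limit} and~\ref{s:nonlinear}.

\begin{theorem}[Existence of antidamped modes]\label{t:mode}
For every sufficiently small $\omega>0$ there is an antidamped mode
$\lambda\in(3/4,5/6)$.
\end{theorem}

\begin{theorem}[Antidamping implies instability]\label{t:criterion}
If $\phi_\omega$ has an antidamped mode, then the conclusions of
Theorem~\ref{t:main} hold for this $\omega$.
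\end{theorem}

\begin{remark}
Theorem~\ref{t:criterion} assumes nothing about the thresholds, the other
eigenvalues, or resonances among them. This is why Theorem~\ref{t:main} has
no exceptional frequencies.
\end{remark}

\begin{remark}
We do not compute $\omega_0$, and we do not claim that this slow instability
is the one seen in \cite{SQM14}. The perturbations are small in Sobolev
norms; we make no claim about weighted norms.
\end{remark}

\section{Reduction to a scalar equation}\label{s:scalar}

\subsection{Identities for the densities}

The next lemma is a massive version of the light-cone computation of Neveu
and Papanicolaou \cite{NP78}.

\begin{lemma}\label{l:ident}
There are real gauge-invariant quadratic forms $\mathsf e,\mathsf j,\mathsf p$
in $\psi$ and its first derivatives such that, for smooth solutions of
\eqref{nld} and $\cS=\psi^*\beta\psi$,
\begin{gather}
\cS=\mathsf e-\mathsf p,\qquad
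\mathsf e_t+\mathsf j_x=0,\qquad \mathsf j_t+\mathsf p_x=0,\label{cons}\\
\cS(\cS_{tt}-\cS_{xx})-\cS_t^2+\cS_x^2+\cS^4-2\cS^3
=4(\mathsf{ep}-\mathsf j^2).\label{ma}
\end{gather}
On the solitary wave, $\mathsf e=S$ and $\mathsf j=\mathsf p=0$.
\end{lemma}

\begin{proof}
Put $u=(\psi_1+\ii\psi_2)/\sqrt2$, $v=(\ii\psi_1+\psi_2)/\sqrt2$,
$\p_\pm=\p_t\pm\p_x$, $a\wedge b=2\Im(\bar ab)$, and $\mathsf m=1-\cS$. Then
\[
\p_+u=-\mathsf mv,\quad \p_-v=\mathsf mu,\quad \cS=u\wedge v,\quad
\p_-\cS=\p_-u\wedge v,\quad \p_+\cS=u\wedge\p_+v .
\]
For $h_1=u\wedge\p_-u$ and $h_2=v\wedge\p_+v$ we get
$\p_+h_1=\mathsf m\,\p_-\cS-\cS\,\p_-\mathsf m=\p_-\cS$, and likewise
$\p_-h_2=\p_+\cS$. Also $\p_+\p_-\cS=-\mathsf m^2\cS+\p_-u\wedge\p_+v$.
The Pl\"ucker relation for four vectors in the plane gives
\[
\cS\,(\p_-u\wedge\p_+v)=h_1h_2+\p_+\cS\,\p_-\cS .
\]
Set $4\mathsf e=2\cS-h_1-h_2$, $4\mathsf j=h_2-h_1$ and
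$4\mathsf p=-2\cS-h_1-h_2$. Then \eqref{cons} holds, and
$h_1h_2=\cS^2+4(\mathsf{ep}-\mathsf j^2)$ gives \eqref{ma}. On the solitary
wave, \eqref{cons} shows that $\mathsf j$ and $\mathsf p$ are constant, hence
zero.
\end{proof}

This proof is algebraic. It remains valid when $\psi$ and $\bar\psi$ are
treated as independent, and for solutions modulo a power of a formal
parameter $\varepsilon$.

Let $z\ne0$. We write the first variation of $\mathsf p$ in the direction
$e^{-\ii zt}\bm r$ as $-w\chi e^{-\ii zt}$, and define
$T_z\bm r=S^{-1/2}\chi$. Thus $T_z$ is a first order differential operator.
Its coefficients are rational in $z$ and linear in $S^{-1/2}(\phi,\phi')$, so
they converge exponentially as $x\to\pm\infty$. Put
\[
H=-\p_x^2+\kappa^2+\tfrac34S^2,\qquad
M(z)=(H-w)^2-4\omega^2w-H\circ S^2 .
\]

\begin{lemma}\label{l:reduce}
Let $(\cL-z\Sigma)\bm r=0$ and $f=T_z\bm r$. Then $M(z)f=0$.
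If $(\cL-2z\Sigma)\bm Y=\cN_2(\bm r,\bm r)$, then there is a function
$f_2=T_{2z}\bm Y+O(S^{-1/2}|\bm r|^2)$ with $M(2z)f_2=F_z[f]$, where
\begin{equation}\label{source}
F_z[f]=S^{-3/2}\big(\sigma'^2-\sigma\sigma''+6(S^2-S)\sigma^2
+4w(\chi\chi''-\chi'^2)\big),
\end{equation}
$\chi=S^{1/2}f$ and $\sigma=\chi''+w\chi$. The error bound also holds for the
derivatives. If $\bm r$ is even, so is $f$; if $\bm Y$ is even too, so is
$f_2$.
\end{lemma}

\begin{proof}
The function $\varepsilon e^{-\ii zt}\bm r+\varepsilon^2e^{-2\ii zt}\bm Y$
solves \eqref{eq-r} with $\nu=0$ modulo $\varepsilon^3$. By \eqref{cons}, the
first variations of $\mathsf j,\mathsf e,\cS$ have amplitudes $\ii z\chi'$,
$\chi''$ and $\sigma=\sigma(\bm r)=\chi''+w\chi$. The same relations hold at
order $\varepsilon^2$, with a function $\chi_2$ and with $2z$ in place of $z$.
The function $\Lambda=S'/S$ satisfies
\[
\Lambda'=S^2-2S,\qquad \Lambda^2=S^2-4S+4\kappa^2 .
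\]
Hence the first order of \eqref{ma}, divided by $-S$, reads
\begin{equation}\label{chi}
\big((\p_x-\Lambda)^2+2S-2S^2+w\big)(\p_x^2+w)\chi-4w\chi=0 .
\end{equation}
At the second order we get the same operator at $2z$, applied to $\chi_2$,
with right-hand side $S^{1/2}F_z[f]$. We put $f_2=S^{-1/2}\chi_2$. These
equations express $\chi$ and $\chi_2$ through the variations of $\cS$, which
gives the claim on parity.

Let $A_\pm=\p_x\pm\Lambda/2$. Then
\[
-A_-A_+=H-S^2,\quad -A_+A_-=H-2S,\quad A_-^2+A_+^2+2S-2S^2=4\kappa^2-2H .
\]
Substituting $A_+=A_-+\Lambda$ and using $\Lambda''=(2S^2-2S)\Lambda$, we also
get $(A_-^2+2S-2S^2)A_+=-HA_-$. Therefore the operator in \eqref{chi},
conjugated by $S^{1/2}$, is
\[
(A_-^2+2S-2S^2+w)(A_+^2+w)-4w=M(z).\qedhere
\]
\end{proof}

The map $T_z$ plays the role of the Darboux transformations used for
Schr\"odinger equations in \cite{CGNT07,Mar22}. By \eqref{chi}, it maps real
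solutions to real solutions when $z$ is real.

\subsection{Flux and Krein signature}

Let $z$ be real, $z\ne0,\pm2\omega$. With a function $f$ we associate $g$ by
$wg=(2w+S^2-H)f$. Then $M(z)f=w\big((w-4\omega^2)f-Hg\big)$. Set
\[
\varrho=\frac w{w-4\omega^2},\qquad
W(f,\tilde f)=f\tilde f'-f'\tilde f-\varrho\,(g\tilde g'-g'\tilde g),
\]
and $\cF(f)=W(\Re f,\Im f)=\Im(\bar ff'-\varrho\bar gg')$. Differentiation
gives
\begin{equation}\label{green}
W(f,\tilde f)'=\frac{\varrho}{w}\big(\tilde g\,M(z)f-g\,M(z)\tilde f\big).
\end{equation}
On solutions of $M(z)f=0$, the form $W$ is constant and nondegenerate.

\begin{lemma}\label{l:flux}
If $(\cL-z\Sigma)\bm r=0$, then $\bm r^*\alpha\bm r=2w\,\cF(T_z\bm r)$.
In particular, $T_z$ is an isomorphism between the two solution spaces.
\end{lemma}

\begin{proof}
Both sides are constant in $x$. As forms in $\bm r(0)$ they are rational in
$z$, so we may assume $z>1+\omega$. We compare them at $+\infty$, where cross
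terms between different wave numbers must vanish.

Take a plane wave $c\,e^{\ii kx}$, $|c|=1$, in the component $r_\pm$. Let
$E=\omega\pm z$, so that $k^2=E^2-1$ and $cc^*=(E+k\alpha+\beta)/(2E)$. Since
$|\phi|^2/S\to1/\omega$,
\[
c^*\alpha c=\frac kE,\qquad
\frac{|\sigma|^2}{S}\to\frac{E+\omega}{2\omega E}.
\]
Asymptotically $\sigma=((\ii k-\kappa)^2+w)\chi$, and
$|(\ii k-\kappa)^2+w|^2=4w$. Also $g=\frac{E-3\omega}{E-\omega}f$. Thus
\begin{equation}\label{wave}
|f|^2=\frac{E+\omega}{8\omega Ew},\qquad
\cF(f)=\frac{4\omega k}{E+\omega}|f|^2=\frac k{2wE}.
\end{equation}
This proves the identity. Since $\alpha$ is invertible, $T_z$ is injective.
Both solution spaces have dimension four.
\end{proof}

By dimension count, $T_z$ also identifies the subspaces of even solutions, of
outgoing solutions for $z>1+\omega$, and of solutions decaying at $+\infty$
for $0<z<1-\omega$.

\begin{lemma}\label{l:krein}
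Let $2\omega<\lambda<1-\omega$, and let $\bm\xi\ne0$ be a real even $L^2$
solution of $(\cL-\lambda\Sigma)\bm\xi=0$. Then
$\langle\bm\xi,\Sigma\bm\xi\rangle>0$.
\end{lemma}

\begin{proof}
Take a smooth family of real solutions $\bm r_z$, decaying at $+\infty$, with
$\bm r_\lambda=\bm\xi$. Let $\tilde{\bm r}_z(x)=\beta\bm r_z(-x)$.
Lemma~\ref{l:flux}, applied to $\tilde{\bm r}_z+\ii\bm r_z$, gives
\[
-\tilde{\bm r}_z\cdot J\bm r_z=w\,W(T_z\tilde{\bm r}_z,T_z\bm r_z).
\]
Both sides vanish at $z=\lambda$. At this point, with $f=T_z\bm r_z$, the
equations differentiated in $z$ give
\[
(\bm\xi\cdot J\p_z\bm r_z)'=\bm\xi\cdot\Sigma\bm\xi,\qquad
W(f,\p_zf)'=-2\lambda\big(2f^2-(1+\varrho)fg\big),
\]
and the same for the reflected family. We integrate over the two half-lines
and use $g=(w-4\omega^2)H^{-1}f$ to obtain
\[
\langle\bm\xi,\Sigma\bm\xi\rangle
=4\lambda^3\big(\|f\|_{L^2}^2-(\lambda^2-2\omega^2)\langle f,H^{-1}f\rangle\big).
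\]
This is positive because $H\ge\kappa^2>\lambda^2$.
\end{proof}

\subsection{Absence of outgoing solutions}

\begin{lemma}\label{l:regular}
If $\omega\le1/2$, then every $z\ge3$ is regular.
\end{lemma}

\begin{proof}
Let $f$ be an even solution of $M(z)f=0$ with
$f=\sum_\pm t_\pm e^{\ii k_\pm x}+o(1)$ at $+\infty$. Put
\[
u=z(f-g),\quad U=4\omega^2+S^2,\quad V=\kappa^2+\tfrac34S^2,\quad
q=\sqrt{w-1+4\omega^2}.
\]
Then $(H-S^2-w)f=zu$, $Hg=(w-4\omega^2)f$ and $u''+q^2u=U(\frac34u-zf)$.
It follows that
\[
I=U^{-1}|u'-\ii qu|^2-\tfrac34|u|^2+w|f|^2
+\varrho(|g'|^2-V|g|^2)-2q\Im(\bar ff')
\]
satisfies
\[
I'=-U'\big(U^{-2}|u'-\ii qu|^2+\tfrac34\varrho|g|^2\big)\ge0,\qquad x\ge0 .
\]
Since $f$ is even, $\cF(f)=0$. By \eqref{wave}, the two numbers
$k_\pm|t_\pm|^2/(z\pm2\omega)$ have a common value $\ell\ge0$. On the two
waves $u=\pm2\omega f$. Since $I$ has a limit, it has no cross terms at
infinity, and
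\[
I(+\infty)=4\ell\sum_\pm\big(zk_\pm-(z\pm2\omega)q\big)
=4\ell z\,(k_++k_--2q)\le0,
\]
because $k_+^2+k_-^2<2q^2$. Hence $I(0)\le0$. On the other hand, $U(0)\le4$
and $\varrho V(0)\le9/2$, so
\[
I(0)\ge\tfrac14w|u|^2+2z\Re(\bar ug)+(w-\tfrac92)|g|^2 \quad\text{at }x=0 .
\]
This form is positive definite for $w\ge9$. Thus $f,g,f',g'$ vanish at $0$,
and $f=0$.
\end{proof}

\section{The limit of small frequency}\label{s:limit}

In this section we move the origin to the right front. That is, we replace
$x$ by $x+L$, where $L=(2\kappa)^{-1}\log(2/\omega)$. Then
\[
S=\frac{2\kappa^2}{1+e^{2\kappa x}+e^{-2\kappa(x+2L)}},
\]
and ``even'' refers to the point $-L$. For $\omega=0$ we put
$S=2/(1+e^{2x})$. We identify solutions with their Cauchy data at $x=0$.

Let $\cO_\omega(z)$ be the two-dimensional space of solutions of $M(z)f=0$
which at $+\infty$ decay (if $0<z<1-\omega$) or are outgoing (if
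$z>1+\omega$). For $\omega=0$ this means $f\sim(c_1+c_2x)e^{-\mu x}$, where
\[
\mu=\sqrt{1-w}\quad(z<1),\qquad \mu=-\ii\sqrt{w-1}\quad(z>1).
\]
At $+\infty$ the coefficients converge exponentially, uniformly in $\omega$.
The two characteristic roots which define $\cO_\omega$ stay away from the
other two. Hence $\cO_\omega(z)$ is continuous in $(\omega,z)$ up to
$\omega=0$, for $z\ne1$. For $z>1$ and small $\omega$, solutions with bounded
Cauchy data are $O(1+x)$ on $x\ge0$, uniformly in $\omega$.

On $[-L,0]$ we have $M(z)=P(\p_x)$ up to coefficients of size $O(e^x)$, where
\begin{gather*}
P(\zeta)=(\zeta^2+w)(\zeta^2+w-4)-4w=(\zeta^2+k^2)(\zeta^2-\delta^2),\\
k(z)^2=w-2+2\sqrt{1+w},\qquad \delta(z)^2=2-w+2\sqrt{1+w}.
\end{gather*}
We have $1<\delta<2$ for $0<z\le5/2$, and $\delta$ decreases to $0$ as
$z\uparrow\sqrt8$. The function $k$ increases, while $k(z)/z$ strictly
decreases. In particular,
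\begin{equation}\label{nonres}
k(2z)<2k(z).
\end{equation}

\subsection{Explicit solutions for a single front}

In this subsection and the next, $\omega=0$ and $\cO=\cO_0$.

\begin{lemma}\label{l:mb}
Let $0<z\le5/2$, $z\ne1$. The elements of $\cO(z)$ which are bounded at
$-\infty$ are the multiples of one function
\[
\varphi_z=B_+e^{\ii kx}+B_-e^{-\ii kx}+O(e^{x}),\qquad x\to-\infty,
\qquad B_\pm\ne0 .
\]
It is analytic in $\mu$, including at $\mu=0$. It is real for $z<1$, and
$|B_-|<|B_+|$ for $z>1$.
\end{lemma}

\begin{proof}
With $y=S\sigma$, equation \eqref{chi} reads
\[
8w\chi=(\p_x^2+w-4)y+e^{2x}\big((\p_x+4)^2+w\big)y .
\]
The relation $\sigma=\chi''+w\chi$ then becomes the hypergeometric equation
\begin{equation}\label{hyp}
P(\p_x)y+e^{2x}\big((\p_x+3)^2-\mu^2\big)^2y=0 .
\end{equation}
Conversely, each solution of \eqref{hyp} gives a solution of \eqref{chi}.
Consider the Mellin--Barnes integral
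$y=\frac1{2\pi\ii}\int_{\Re\zeta=-5/2}G(\zeta)e^{\zeta x}d\zeta$ with
\[
G(\zeta)=\frac{\Gamma(\frac{\ii k-\zeta}2)\,\Gamma(\frac{-\ii k-\zeta}2)\,
\Gamma(\frac{\delta-\zeta}2)\,\Gamma(\frac{\zeta+3+\mu}2)^2}
{\Gamma(1+\frac{\zeta+\delta}2)\,\Gamma(\frac{\mu-1-\zeta}2)^2}.
\]
The function $G$ decays exponentially on vertical lines and satisfies
\[
P(\zeta+2)G(\zeta+2)=-\big((\zeta+3)^2-\mu^2\big)^2G(\zeta).
\]
Since $PG$ has no poles in $-5/2\le\Re\zeta\le-1/2$, the integral solves
\eqref{hyp}. Let $\varphi_z$ be the corresponding function $f$.

Moving the contour to the left, across the double pole $-3-\mu$, shows that
$\varphi_z\in\cO(z)$. Moving it to the right gives the expansion at $-\infty$.
Up to a common nonzero factor,
\[
B_\pm=\frac{\Gamma(\mp\ii k)\,\Gamma(\frac{\delta\mp\ii k}2)\,
\Gamma(\frac{3+\mu\pm\ii k}2)^2}
{\Gamma(1+\frac{\delta\pm\ii k}2)\,\Gamma(\frac{\mu-1\mp\ii k}2)^2}\ne0 .
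\]
For $\mu=-\ii k_0$ with $k_0>0$, the identity
$|\Gamma(\frac12+\ii\tau)|^2=\pi/\cosh\pi\tau$ yields
\[
\Big|\frac{B_-}{B_+}\Big|
=\frac{\cosh^2(\pi(k-k_0)/2)}{\cosh^2(\pi(k+k_0)/2)}<1 .
\]
Finally, replace $\delta$ by $-\delta$ in $G$. The same argument gives another
element of $\cO(z)$. Since $1<\delta<2$, its residue at $\zeta=-\delta$ is not
zero, so it is unbounded at $-\infty$. This proves uniqueness.
\end{proof}

For $\vartheta\in\R$, let $\cE^\vartheta(z)$ be the two-dimensional space of
solutions of the form $c\cos(kx+\vartheta)+o(1)$ at $-\infty$, with $c\in\C$.
By Lemma~\ref{l:mb},
\begin{equation}\label{transv}
\cO(z)\cap\cE^\vartheta(z)=\{0\},\qquad 1<z\le5/2 .
\end{equation}
For $0<z<\sqrt8$, let $u_z=e^{\delta x}(1+O(e^{2x}))$ be the real solution
which decays at $-\infty$. It is given by a power series in $e^{2x}$, and the
error bound is uniform as $z\uparrow\sqrt8$.

\subsection{Radiation of the second harmonic}

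Let $\lambda\in(3/4,5/6)$, so that $\mu(\lambda)>0.55$. Consider the real
equation
\begin{equation}\label{forced}
M(2\lambda)f=F,\qquad F=F_\lambda[\varphi_\lambda].
\end{equation}
At $+\infty$ we have $F=O(e^{-x/10})$, so there is a unique solution $f_d$
which decays there. The outgoing solutions are $f_d+h$ with
$h\in\cO(2\lambda)$, and their flux at $+\infty$ is $\cF(h)$.

At $-\infty$, with $k=k(\lambda)$,
\begin{equation}\label{Fexp}
F=F_0+F_+e^{2\ii kx}+F_-e^{-2\ii kx}+O(e^x).
\end{equation}
By \eqref{nonres}, the equation with constant coefficients has a unique
solution $b$ in the span of $1,e^{\pm2\ii kx}$, and $b$ is real. Each solution
of \eqref{forced} is $b+o(1)$ plus a homogeneous solution. It is bounded at
$-\infty$ exactly when $W(u_{2\lambda},f)\to0$ there. Put
\[
\Delta(\lambda)=\lim_{x\to-\infty}W(u_{2\lambda},f_d).
\]

\begin{lemma}\label{l:Delta}
The function $\Delta$ is real-analytic on $(3/4,5/6)$ and is not identically
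zero.
\end{lemma}

\begin{proof}
We continue $\Delta$ in $\mu=\sqrt{1-\lambda^2}$, first along the real axis to
$0$ and then along the imaginary axis towards $-\ii$. Along this path
$\lambda$ increases to $\sqrt2$.

Near the closed path, the Mellin--Barnes integral gives
\[
F=e^{(1-2\mu)x}\mathsf q(x)+O(e^{-x/2}),\qquad x\to+\infty,
\]
with a polynomial $\mathsf q$. The characteristic roots of $M(2\lambda)$ at
$+\infty$ are $\pm\ii\sqrt{4\lambda^2-1}$. They are close to the imaginary
axis, and they differ from $1-2\mu$ because $\mu\ne1$. We remove the leading
term of $F$ by a function $e^{(1-2\mu)x}\mathsf q_1(x)$, with $\mathsf q_1$ a
polynomial, and solve for the rest by a Volterra equation from $+\infty$.
This continues $f_d$ analytically along the whole path, including its
endpoint.

Let $g$ be associated with $u_{2\lambda}$, and let $\delta=\delta(2\lambda)$.
By \eqref{green},
\[
\Delta=W(u_{2\lambda},f_d)(0)+\frac1{4\lambda^2}\int_{-\infty}^0gF\,dx,
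\qquad
g=\frac{4\lambda^2}{4-\delta^2}\,e^{\delta x}\big(1+O(e^{2x})\big).
\]
So $\Delta$ is analytic near every point of the path except the endpoint.
As $\lambda\uparrow\sqrt2$ we have $\delta\downarrow0$, and \eqref{Fexp} gives
\[
\Delta=\frac{F_0}{4\delta}+O(1).
\]
It remains to compute $F_0$. Let $w=\lambda^2$ and $d=k^2-w=2\sqrt{1+w}-2$.
Then $0<d<w$ and $d^2=4w-4d$. At $-\infty$ we have $S=2$, $\sigma=-d\chi$ and
$\chi'^2-\chi\chi''=8k^2B_+B_-$, and the mean of $\chi^2$ is $4B_+B_-$. By
\eqref{source},
\[
2^{3/2}F_0=\big(8k^2(d^2-4w)+48d^2\big)B_+B_-=16\,d\,(d-2w)B_+B_- .
\]
By Lemma~\ref{l:mb} this is not zero at $\lambda=\sqrt2$. Hence $\Delta$ is
unbounded along the path.
\end{proof}

By \eqref{transv}, for each $\vartheta$ there is exactly one outgoing solution
$f^\vartheta$ of \eqref{forced} such that
\begin{equation}\label{ftheta}
f^\vartheta=b+c\cos(k(2\lambda)x+\vartheta)+o(1),\qquad x\to-\infty,
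\end{equation}
for some $c\in\C$. Its flux $\Phi_0(\vartheta)$ at $+\infty$ is continuous and
$\pi$-periodic in $\vartheta$.

\begin{lemma}\label{l:negative}
If $\Delta(\lambda)\ne0$, then $\Phi_0(\vartheta)<0$ for some $\vartheta$.
\end{lemma}

\begin{proof}
We work at $z=2\lambda$. The solution space is $\cO\oplus\overline{\cO}$.
Evaluation at $+\infty$ shows that the two summands are orthogonal for the
Hermitian form $\cF$, so $\cF$ is nondegenerate on $\cO$. The solution
$f\sim e^{-\mu x}$ has $g\sim f$ and is therefore a null vector. Thus $\cF$
has signature $(1,1)$ on $\cO$. Evaluation at $-\infty$ gives
\[
\cF(\varphi_z)=k\Big(1-\frac{w^2}{(k^2+4)^2}\Big)\big(|B_+|^2-|B_-|^2\big)>0 .
\]
Choose the real solution $v$ for which $h=u_z+\ii v\in\cO$. Both $u_z$ and
$\bar h$ are $\cF$-orthogonal to $\varphi_z$, the first because it decays at
$-\infty$. So $h=2u_z-\bar h$ is orthogonal to $\varphi_z$, and
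\[
W(u_z,v)=\cF(h)<0 .
\]
Put $\tau=\Delta(\lambda)/W(u_z,v)$, a nonzero real number, and consider the
outgoing solution
\[
f=f_d+\ii\tau h=(f_d-\tau v)+\ii\tau u_z .
\]
At $-\infty$ its real part is bounded, by the choice of $\tau$, and its
imaginary part decays. Hence it has the form \eqref{ftheta} for some
$\vartheta$. Its flux is $\tau^2\cF(h)<0$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:mode}}

We return to $\omega>0$.

\begin{lemma}\label{l:plateau}
Let $1/2\le z\le5/2$ and let $\omega$ be small. Suppose that $f$ is even, that
its Cauchy data at $0$ are bounded by $1$, and that $|M(z)f|\le e^{x/2}$ on
$[-L,0]$. Then
\[
f=c\cos k(x+L)+O(e^{x/2})\quad\text{on }[-L,0],\qquad c=O(1),
\]
with three derivatives, uniformly in $\omega$ and $z$.
\end{lemma}

\begin{proof}
Diagonalize the first order system for $P(\p_x)$. We get $f=\sum y_\zeta$,
where $\zeta\in\{\pm\ii k,\pm\delta\}$ and
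\[
y_\zeta'=\zeta y_\zeta+O(e^x|y|+e^{x/2}),\qquad y_\zeta(-L)=y_{-\zeta}(-L).
\]
Integrate $y_{\pm\ii k}$ and $y_\delta$ to the left from a point $-x_0$, and
$y_{-\delta}$ to the right from $-L$. On $[-L,-x_0]$ this gives
$\sup|y|\le C(x_0)+Ce^{-x_0}\sup|y|$. Taking $x_0$ large, we get $y=O(1)$. The
same integrations now give $y_{\pm\delta}=O(e^{x/2})$. Integrating
$y_{\pm\ii k}$ from $-L$ completes the proof.
\end{proof}

Let $\cE_\omega(z)$ be the two-dimensional space of even solutions of
$M(z)f=0$. By Lemma~\ref{l:plateau},
\begin{equation}\label{Econv}
\cE_\omega(z)\to\cE^\vartheta(z_0)\quad\text{if}\quad
\omega\to0,\quad z\to z_0,\quad k(z)L\to\vartheta \bmod \pi .
\end{equation}
Indeed, every limit plane is contained in $\cE^\vartheta(z_0)$.

\medskip\noindent{\bf Step 1. Choice of a frequency.}
The analytic function $\varpi(\lambda)=2k'(2\lambda)/k'(\lambda)$ is not
constant. Otherwise it would equal its limit $2$ at $\lambda=0$, contrary to
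\eqref{nonres}. By Lemma~\ref{l:Delta} we can fix $\lambda_*\in(3/4,5/6)$ such
that $\Delta(\lambda_*)\ne0$ and $\varpi=\varpi(\lambda_*)$ is irrational. By
Lemma~\ref{l:negative}, $\Phi_0<0$ on a closed interval $\Theta$ of positive
length.

\medskip\noindent{\bf Step 2. Internal modes.}
The real function $\varphi_{\lambda_*}$ lies in
$\cE^{\vartheta_*}(\lambda_*)$ for some $\vartheta_*$. Take real solutions
$v_1\sim\cos kx$ and $v_2\sim-\sin kx$ at $-\infty$. Then $u_{\lambda_*}$ and
$v_1\cos\vartheta+v_2\sin\vartheta$ form a basis of
$\cE^\vartheta(\lambda_*)$. By Lemma~\ref{l:mb}, their determinant with a real
basis of $\cO_0(\lambda_*)$ is $c\sin(\vartheta-\vartheta_*)$, with $c\ne0$.

Put $\vartheta=k(z)L$ and project these two bases orthogonally onto
$\cE_\omega(z)$ and $\cO_\omega(z)$. By \eqref{Econv}, for
$z-\lambda_*=O(1/L)$ we obtain bases of these spaces. Their determinant is
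real, continuous in $z$, and equal to $c\sin(k(z)L-\vartheta_*)+o(1)$.

Hence, for any fixed $J_0$ and all small $\omega$, there are $J_0$ consecutive
integers $j$ and numbers $\lambda_j=\lambda_*+O(1/L)$ with
\[
\cE_\omega(\lambda_j)\cap\cO_\omega(\lambda_j)\ne\{0\},\qquad
k(\lambda_j)L=\vartheta_*+\pi j+o(1).
\]
The intersection is one-dimensional, as it is in the limit. Moreover,
\[
k(2\lambda_{j+1})L-k(2\lambda_j)L=\pi\varpi+o(1).
\]
Since $\varpi$ is irrational, we can fix $J_0$ so that for every small
$\omega$ one of the $\lambda_j$ satisfies $k(2\lambda_j)L\in\Theta$ modulo
$\pi$. Call it $\lambda$.

Condition 1 of Definition~\ref{d:anti} holds by Lemmata~\ref{l:flux} and
\ref{l:krein}. The points $2\lambda$ and $3\lambda$ are regular for small
$\omega$, by \eqref{transv}, \eqref{Econv} and compactness in $\vartheta$. For
$n\ge4$ we have $n\lambda>3$, and Lemma~\ref{l:regular} applies. This proves
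condition 2.

\medskip\noindent{\bf Step 3. The sign of the flux.}
Suppose that $\Phi\ge0$ along a sequence $\omega\to0$. We may assume that
$k(2\lambda)L\to\vartheta\in\Theta$ modulo $\pi$. Normalize $\bm\xi$ so that
$f_1=T_\lambda\bm\xi\to\varphi_{\lambda_*}$. Let $f_2$ be the even function
given by Lemma~\ref{l:reduce}. For each $\omega$, $S^{-1/2}|\bm\xi|^2$ decays
exponentially. So $f_2$ is outgoing, and by Lemma~\ref{l:flux}
\begin{equation}\label{PhiF}
\Phi=8\lambda^2\lim_{x\to+\infty}\cF(f_2).
\end{equation}

On $x\ge0$ we have $F_\lambda[f_1]=O(e^{-x/10})$ uniformly in $\omega$. On
$[-L,0]$, Lemma~\ref{l:plateau} shows that $F_\lambda[f_1]$ is a bounded
combination of $1$ and $\cos2k(\lambda)(x+L)$, plus $O(e^{x/2})$. By
\eqref{nonres} there is another such combination $b_\omega$ with
$M(2\lambda)(f_2-b_\omega)=O(e^{x/2})$, and $b_\omega\to b$ locally uniformly.
So Lemma~\ref{l:plateau} applies to $f_2-b_\omega$.

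The Cauchy data of $f_2$ stay bounded. Otherwise, dividing by their norm, we
would obtain in the limit a nonzero element of
$\cO_0(2\lambda_*)\cap\cE^\vartheta(2\lambda_*)$, contrary to \eqref{transv}.
Every limit of $f_2$ is an outgoing solution of \eqref{forced} of the form
\eqref{ftheta}, so $f_2\to f^\vartheta$. By \eqref{green} and dominated
convergence, the limit in \eqref{PhiF} tends to $\Phi_0(\vartheta)<0$. This
contradiction proves condition 3. \qed

\section{Construction of an escaping solution}\label{s:nonlinear}

In this section we prove Theorem~\ref{t:criterion}. Put $s=-t$. We look for a
solution of \eqref{eq-r} of the form
\[
\bm r=\sum_{n\in\mathbb Z}e^{-\ii n\lambda t}\bm r_n(s),\qquad
\bm r_{-n}=\bm r_n^\dagger,\qquad \nu=\nu(s).
\]
Let $\bm G_n$ be the harmonics of
$\bm G=\cN_2(\bm r,\bm r)+\cN_3(\bm r)+\nu(\bm\phi+\bm r)$. The equations are
\begin{equation}\label{harm}
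(\cL-n\lambda\Sigma+\ii\Sigma\p_s)\bm r_n=\bm G_n .
\end{equation}
We solve them exactly for the Borel transforms in $s$, on a short interval of
the dual variable. This device is standard for ordinary differential
equations; see \cite{Cos09}. It leaves an exponentially small error, which we
can remove without knowing the rest of the spectrum.

\subsection{An algebra of Borel transforms}

Let $0<p_0\le1/2$ and $c>0$, and let $E$ be a Banach space. We denote by
$\fA^c(E)$ the Banach space of functions
\[
f(p)=\int_\R p^{c-1+\ii\tau}\,d\mathsf m(\tau),\qquad 0<p<p_0,
\]
where $\mathsf m$ is an $E$-valued measure of finite variation. The norm is
the infimum of the variations. We call $c$ the \emph{order}.

We think of $f$ as representing $\int e^{-ps}f(p)\,dp$, and use notation
accordingly. The product of $f$ and $g$ is the convolution
$\int_0^pf(p')g(p-p')\,dp'$. The operator $\p_s$ is multiplication by $-p$.
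The symbol $s^{-\zeta}$ stands for $p^{\zeta-1}/\Gamma(\zeta)$, and $|f|^2$
stands for the product of $f$ and $\bar f$.

\begin{lemma}\label{l:algebra}
The following hold with constants independent of $p_0$.
\begin{enumerate}
\item
The product is bounded from $\fA^c\times\fA^{c'}$ to $\fA^{c+c'}$, and $\p_s$
is an isometry of $\fA^c$ onto $\fA^{c+1}$.
\item
For real $b$, the rule $s^{\ii b}s^{-\zeta}=s^{\ii b-\zeta}$ defines a bounded
operator on $\fA^c$. It commutes with products and obeys the Leibniz rule.
\item
Let $A(p)$ be an operator function on $(0,2p_0)$ with
$\|(p\p_p)^jA\|\le p^d$ for $j\le2$. For $0<\eta<c+d$, the map
$f\mapsto A(p)f(p)$ from $\fA^c$ to $\fA^{c+d-\eta}$ has norm $O(p_0^\eta)$.
In particular, so does the inclusion $\fA^{c+\eta}\subset\fA^c$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part 1 follows from the bound $|B(c+\ii\tau,c'+\ii\tau')|\le B(c,c')$ for the
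beta function. In part 2, the ratio
$\Gamma(c+\ii\tau)/\Gamma(c+\ii\tau-\ii b)$ is bounded by Stirling's formula.
The result does not depend on $\mathsf m$ or $c$: its product with $s^{-1}$ is
$s^{\ii b-1}f$, and multiplication by $s^{-1}$ is injective. The identities
are checked on monomials. For part 3, multiply $p^{\eta-d}A(p)$ by a smooth
cutoff at $p\sim p_0$. As a function of $\log p$, it has $W^{2,1}$ norm
$O(p_0^\eta)$. So its Fourier transform has $L^1$ norm $O(p_0^\eta)$.
\end{proof}

Fix a small $\eta>0$. We write $c-$ for an order $c-C\eta$, with $C$ an
absolute constant. Only finitely many orders occur, and $p_0$ is chosen last.

\subsection{Solving for the harmonics}

Write
\[
\bm r=\bm v+\bm u,\qquad
\bm v=a\,e^{-\ii\lambda t}\bm\xi+\bar a\,e^{\ii\lambda t}\bm\xi^\dagger,
\]
\[
a=\sqrt A\,s^{-1/2-\ii b}+\tilde a,\qquad \nu=\nu_1s^{-1}+\tilde\nu .
\]
The constants $A>0$, $b,\nu_1\in\R$ and $\epsilon\in(0,1/8)$ will be chosen
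independently of $p_0$. The pair $(\tilde a,\tilde\nu)$, with $\tilde\nu$
real, ranges over the unit ball of $\fA^{1/2+\epsilon}\times\fA^{1+\epsilon}$.
We write $O_E(c)$ for an element of $\fA^c(E)$ which is a bounded Lipschitz
function of $(\tilde a,\tilde\nu)$, uniformly in $p_0$. All operations below
preserve the symmetry $\bm r_{-n}=\bm r_n^\dagger$.

Let $\mathfrak B^c$ be the space of sequences $(\bm u_n)$ with
\[
(\bm u_n)_{|n|\ge2}\in\fA^c(\ell^1X_\infty)\cap\fA^{c-1/2}(\ell^1X),
\qquad \bm u_0,\bm u_{\pm1}\in\fA^c(H^{N+1}),
\]
and let $\mathfrak C^c=\fA^c(\ell^1X_+)+\fA^{c+1/2}(\ell^1X)$. We define a
linear solution operator
\begin{equation}\label{Gmap}
\mathcal G:\mathfrak C^c\to\mathfrak B^{c-},\qquad c\ge1 .
\end{equation}

\noindent{\bf The harmonics $|n|\le1$.}
Put $\bm\xi_1=\bm\xi$, $\bm\xi_{-1}=\bm\xi^\dagger$ and
$\bm\xi_0=\Sigma\bm\phi$. On even functions, $\cL-n\lambda\Sigma$ is
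self-adjoint and Fredholm, with kernel spanned by $\bm\xi_n$. For $n=0$ this
holds because $\cL$ splits, in the variables $r_+\mp r_-$, into two Dirac
operators. Their kernels are spanned by $\phi$ and by $\phi'$, and $\phi'$ is
not even.

Let $\bm e_{\pm1}=\Sigma\bm\xi_{\pm1}$ and $\bm e_0=\bm\xi_0$, so that
$\langle\bm\xi_n,\bm e_n\rangle\ne0$. For small $p$ the problem
\[
(\cL-(n\lambda+\ii p)\Sigma)\bm u_n\in\bm F_n+\C\bm e_n,\qquad
\bm u_n\perp\bm e_n,
\]
has a unique solution. The solution operator $X\to H^{N+1}$ is analytic in $p$
and real at $p=0$. It defines $\mathcal G$ for these $n$.

\medskip\noindent{\bf The harmonics $|n|\ge2$.}
Here we move $\nu\bm u_n$ to the left and solve
\begin{equation}\label{high}
(\cL-n\lambda\Sigma+\ii\Sigma\p_s-\nu)\bm u_n=\bm F_n .
\end{equation}
Write $\cH=\Sigma\cL=\cH_0+\cV$ with $\cH_0=\Sigma(D-\omega)$, and let
$R_0(z)=(\cH_0-z)^{-1}$. On the real axis we take limits from above. The
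points $n\lambda$ stay away from the thresholds. By \eqref{kernel}, the kernel
of $(p\p_p)^jR_0(n\lambda+\ii p)$ is $O(e^{-p|x-y|/2})$, uniformly in $n$. So
Lemma~\ref{l:algebra}(3) applies to $R_0$, with
\[
d=0\ \ (X_+\to X_\infty),\qquad
d=-\tfrac12\ \ (X_+\to X,\ X\to X_\infty),\qquad
d=-1\ \ (X\to X).
\]
It applies with $d=1$ to $R_0(n\lambda+\ii p)-R_0(n\lambda):X_+\to X_-$.

Let $\tilde\gamma=\p_s^{-1}\tilde\nu\in\fA^\epsilon$ and
$\mathcal U=s^{\ii\nu_1\Sigma}e^{\ii\tilde\gamma\Sigma}$. By
Lemma~\ref{l:algebra}, $\mathcal U^{\pm1}$ are bounded on each $\fA^c$ and
Lipschitz in $\tilde\nu$. The operator
\[
\mathcal R=\mathcal U^{-1}R_0(n\lambda+\ii p)\,\mathcal U
\]
is a right inverse of $\cH_0-n\lambda+\ii\p_s-\nu\Sigma$, with the same
mapping properties as $R_0$. Since $R_0(n\lambda)$ commutes with $\mathcal U$,
\begin{equation}\label{freeze}
\mathcal R-R_0(n\lambda):\ \fA^c(X_+)\to\fA^{(c+1)-}(X_-).
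\end{equation}
Each $1+\cV R_0(n\lambda)$ is invertible on $X_+$, by regularity and the
Fredholm alternative. The inverses are uniformly bounded by
Lemma~\ref{l:high}. By \eqref{freeze}, $1+\cV\mathcal R$ is then invertible on
$\fA^c(\ell^1X_+)$ for small $p_0$. The formula
\[
\mathcal G=\big(\mathcal R-\mathcal R(1+\cV\mathcal R)^{-1}\cV\mathcal R\big)\Sigma
\]
solves \eqref{high} and gives \eqref{Gmap}. On $\fA^c(X_+)$ it equals the
outgoing inverse of $\cL-n\lambda\Sigma$, up to an error in
$\fA^{(c+1)-}(X_-)$.

\medskip\noindent{\bf The fixed point.}
We now solve $\bm u=\mathcal G\bm F(\bm u)$, where $\bm F$ is $\bm G$ without
the terms $\nu\bm u_n$, $|n|\ge2$. For $\bm u$ in a ball of
$\mathfrak B^{1-}$,
\[
\bm F(\bm u)-\nu\bm\phi-\cN_2(\bm v,\bm v)\in\mathfrak C^{3/2-},
\]
with Lipschitz dependence on $\bm u$. Indeed, the terms which are not
exponentially localized in $x$ are $\cN_3(\bm u)$, of order $5/2-$ in $X$, and
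$\nu\bm u_n$ with $|n|\le1$, of order $2-$ in $X$. The other terms have order
at least $3/2-$ in $X_+$. By \eqref{Gmap} and Lemma~\ref{l:algebra}(3), the
map is a contraction for small $p_0$.

Its fixed point $\bm u\in\mathfrak B^{1-}$ satisfies
\begin{equation}\label{uexp}
\bm u=\nu\,\p_\omega\bm\phi+|a|^2\bm Y_0
+a^2e^{-2\ii\lambda t}\bm Y+\bar a^2e^{2\ii\lambda t}\bm Y^\dagger
+O_{\ell^1X_-}(3/2-).
\end{equation}
Here $\bm Y_0$ is a fixed real function, and we used
$\cL\p_\omega\bm\phi=\bm\phi$. Substituting \eqref{uexp} once more, we find
\begin{equation}\label{u1}
\bm G_1=a(\nu\bm Z_1+|a|^2\bm Z_2)+O_X(2-),\qquad
\bm u_1=a(\nu\bm Y_1+|a|^2\bm Y_2)+O_X(2-),
\end{equation}
with fixed coefficients. The functions $\bm Z_1$, $\bm Y_1$ and
$\bm Z_2-2\cN_2(\bm\xi^\dagger,\bm Y)$ are real.

\subsection{The amplitude equations}

To satisfy \eqref{harm}, it remains to solve
\begin{equation}\label{scalar}
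\ii\p_s\langle\bm\xi_n,\Sigma\bm r_n\rangle=\langle\bm\xi_n,\bm G_n\rangle,
\qquad n=0,1 .
\end{equation}
The definition of $\cN_2$ gives
$\bm\xi\cdot\cN_2(\bm\xi^\dagger,\bm Y)=\cN_2(\bm\xi,\bm\xi)\cdot\bm Y$. By
the equation for $\bm Y$, the imaginary part of this function is
$\frac12(\bm Y^*\alpha\bm Y)'$. Its integral is $\Phi$, since
$\bm Y^*\alpha\bm Y$ is odd. So by \eqref{u1}, the equation with $n=1$ is
\begin{equation}\label{amp1}
\ii\p_sa=(c_1|a|^2+c_2\nu)a+O_\C(2-),\qquad
\Im c_1=2\Phi/K<0,\quad c_2\in\R .
\end{equation}

By \eqref{uexp} and \eqref{u1}, up to $O_{X_-}(5/2-)$ the function $\bm G_0$
is a combination of $\nu$, $|a|^2$, $\nu^2$, $\nu|a|^2$ and $|a|^4$. The
coefficients are invariant under $\dagger$, so their pairings with
$\Sigma\bm\phi$ are purely imaginary. The first four coefficients are real,
since they do not involve $\bm Y$. Their pairings therefore vanish. As
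$\langle\bm\phi,\p_\omega\bm\phi\rangle=Q'(\omega)\ne0$, the equation with
$n=0$ is
\begin{equation}\label{amp0}
\p_s(\nu+c_3|a|^2)=c_4|a|^4+O_\R(5/2-),\qquad c_3,c_4\in\R .
\end{equation}

The numbers $c_j$ depend only on $\omega$ and $\bm\xi$. Choose
\[
A=\frac K{4|\Phi|},\qquad \nu_1=-c_3A-c_4A^2,\qquad b=A\Re c_1+c_2\nu_1 .
\]
Because $\Phi<0$, the pair $\tilde a=\tilde\nu=0$ solves
\eqref{amp1}--\eqref{amp0} without the remainders.

Let $\mathcal D$ be the linearization of these truncated equations at that
pair. It maps $\fA^{1/2+\epsilon}\times\fA^{1+\epsilon}$ to
$\fA^{3/2+\epsilon}\times\fA^{2+\epsilon}$. Treat $\tilde a$ and its conjugate
as independent. On the triples
\[
(x_1s^{-1/2-\ii b},\ x_2s^{-1/2+\ii b},\ x_3s^{-1})\,s^{-\zeta},
\]
$\mathcal D$ acts by a $3\times3$ matrix whose determinant is a cubic
polynomial in $\zeta$. Choose $\epsilon$ so that it has no root on the line
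$\Re\zeta=\epsilon$. In the basis of powers of $p$, the matrix tends to an
invertible diagonal matrix at both ends of this line. This is because every
term other than $\p_s\tilde a$, its conjugate, and $\p_s\tilde\nu$ carries a
beta function which tends to zero. The inverse matrix is therefore bounded on
the line. Hence $\mathcal D$ is onto, with preimages bounded independently of
$p_0$. Averaging a preimage with its conjugate restores the reality
conditions.

The remaining terms of \eqref{amp1}--\eqref{amp0} are the remainders and terms
at least quadratic in $(\tilde a,\tilde\nu)$. Their orders exceed those of the
target space by at least $\epsilon$. So in that space their size and Lipschitz
constant are $O(p_0^\epsilon)$. For small $p_0$, successive approximations,
with a bounded preimage chosen for each increment, converge to a solution. We
have solved \eqref{harm} on $(0,p_0)$.

\subsection{Proof of Theorem~\ref{t:criterion}}

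Replace each Borel transform $f$ by the function
$\int_0^{p_0}e^{-ps}f(p)\,dp$. An element of $\fA^c$ gives a function of size
$O(s^{-c})$. This operation commutes with $\p_s$ and respects products up to
$O(e^{-p_0s})$. We obtain a real function $\nu(t)=O(|t|^{-1})$ and a function
$\bm r^0(t)=\bm r^0(t)^\dagger$ which solves \eqref{eq-r} for $t\le-1$ with an
error $O(e^{p_0t})$ in $X$. Moreover,
\begin{equation}\label{app}
\|\bm r^0(t)\|_X\le C|t|^{-1/2+C\eta},\qquad
|\langle\Sigma\bm\xi,\bm r^0(t)\rangle|=(K\sqrt A+o(1))\,|t|^{-1/2}.
\end{equation}

By Lemma~\ref{l:high} and the analytic Fredholm theorem, there is
$p_1\in(0,p_0)$ such that $(\cH-z)^{-1}$ is uniformly bounded on $X$ for
$\Im z=p_1$. By Plancherel's theorem, $\ii\p_t-\cH$ has a bounded inverse on
$e^{p_1t}L^2(\R,X)$. By Duhamel's formula on unit intervals, this inverse also
maps into $e^{p_1t}C_b(\R,X)$.

Write the equation for $\bm r-\bm r^0$, with the same $\nu$, and multiply its
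right-hand side by the indicator of $\{t\le-t_0\}$. On the unit ball of
$e^{p_1t}(L^2\cap C_b)$, the size and the Lipschitz constant of this
right-hand side tend to zero as $t_0\to\infty$. A contraction gives an exact
solution $\bm r=\bm r^0+O(e^{p_1t})$ of \eqref{eq-r} for $t\le-t_0$, with
$\bm r=\bm r^\dagger$. It defines a solution $\psi$ of \eqref{nld}.

After renaming $\eta$, \eqref{app} gives the upper bound in \eqref{rate}. For
the lower bound, note that $\Sigma\bm\xi$ is orthogonal to $\Sigma\bm\phi$ and
$\bm\phi'$, which lie in $\ker\cL$ and span the tangent space to the orbit.
The point of the orbit nearest to $\phi+r$ is within $O(|t|^{-1/2+\eta})$ of
$\phi$. Its difference from $\phi$ therefore has pairing $O(|t|^{-1+2\eta})$
with $\Sigma\bm\xi$. The second relation in \eqref{app} now gives the lower
bound, once $t_0$ is large.

Finally, take $\psi(-T)$, multiplied by a suitable constant phase, as the
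initial value. It tends to $\phi$ in $H^N$ as $T\to\infty$. At time $T-t_0$
the solution is at the fixed positive distance $\dist_0(\psi(-t_0))$ from the
orbit. The flow is continuous in $H^N$ on bounded time intervals, so the
perturbation can be replaced by one in $C_c^\infty$. \qed

\appendix
\section{Appendix: The resolvent at high frequencies}

Let $E_\pm=\omega\pm z$ and $k_\pm^2=E_\pm^2-1$, with $\Im k_\pm\ge\Im z\ge0$.
The two diagonal blocks of $R_0(z)$ have the kernels
\begin{equation}\label{kernel}
\pm\frac\ii2\Big(\alpha\,\mathrm{sgn}(x-y)+\frac{E_\pm+\beta}{k_\pm}\Big)
e^{\ii k_\pm|x-y|}.
\end{equation}
The following estimate is of a known type; compare \cite{CPS17}.

\begin{lemma}\label{l:high}
For $0\le\Im z\le1$ and large $|z|$, the operator $1+\cV R_0(z)$ has a
uniformly bounded inverse on $X_+$.
\end{lemma}

\begin{proof}
The derivative $\p_x$ commutes with $R_0$, and $\cV$ decays exponentially with
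all derivatives. So it suffices to work in $\langle x\rangle^{-2}L^2$.

By \eqref{kernel}, $R_0$ differs by a kernel $O(\langle x-y\rangle/|z|)$ from
the resolvent $R_\infty$ of $-\ii\Sigma\alpha\p_x-\omega\Sigma$. Write
$\cV=\cV_1+\cV_2$, where $\cV_1$ commutes and $\cV_2$ anticommutes with
$\Sigma\alpha$. Let $R_1$ be the resolvent of
$-\ii\Sigma\alpha\p_x-\omega\Sigma+\cV_1$. On each eigenspace of
$\Sigma\alpha$ it is a Volterra operator, in opposite directions on the two
eigenspaces. Its kernel is $e^{\ii z|x-y|}$ times a matrix which does not
depend on $z$ and is bounded, with its first derivatives, for $x\ne y$. We
have
\[
(1+\cV_1R_\infty)^{-1}=1-\cV_1R_1,\qquad
1+\cV R_\infty=(1+\cV_2R_1)(1+\cV_1R_\infty).
\]
The kernel of $R_1\cV_2R_1$ at $(x,x')$ is an integral over $y<\min(x,x')$ or
$y>\max(x,x')$, with phase $z(|x-y|+|y-x'|)$. One integration by parts shows
that it is $O(1/|z|)$. Hence $(\cV_2R_1)^2\to0$ in norm, and $1+\cV_2R_1$ has
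a uniformly bounded inverse.
\end{proof}

\end{document}
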